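\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Sym}{{\mathbb S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Hr}{\mathcal{H}_{\rm rad}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\dd}{\mathsf{d}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Symmetrization for hinged plates]{Symmetrization and Faber--Krahn inequalities\\ for hinged composite plates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{composite plate problem; simply supported plate; P\'olya--Szeg\H{o} principle; Faber--Krahn inequality; buckling load}
\subjclass[2020]{35P15, 35J40, 49Q10, 74K20}

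\begin{abstract}
We prove a second order P\'olya--Szeg\H{o} principle in the plane. A function vanishing on the boundary of a bounded open set can be replaced by a radial function, on the disk of the same area, which lies above its Schwarz rearrangement and has no larger energy, simultaneously for all even, isotropic and convex integrands of the Hessian. For the hinged Kirchhoff--Love plate with any Poisson ratio, we show that the disk is the only minimizer of the first frequency and of the buckling load, and the only maximizer of the compliance, among Lipschitz domains of given area. No convexity or topological assumption is needed. As a consequence, we solve the composite plate problem in which both the shape and the density are free.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\R^2$ be a bounded domain and let $\sigma\in(-1,1)$. This paper deals with the eigenvalue problem
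\begin{equation}\label{weight}
\begin{cases}
\Delta^2 u=\lambda\, p(x)\, u & \qquad \text{in } \Omega \\
u=\Delta u-(1-\sigma)\,\kappa\, u_\nu=0 & \qquad \text{on } \partial\Omega\,,
\end{cases}
\end{equation}
where $\nu$ is the outer normal and $\kappa$ is the curvature of $\partial\Omega$. Its solutions are the vibration modes of a thin plate with shape $\Omega$, density $p$ and Poisson ratio $\sigma$, hinged (simply supported) along the whole boundary. The underlying Kirchhoff--Love energy is
\begin{equation}\label{energy}
\|u\|_\sigma^2:=\int_\Omega\big[(1-\sigma)|D^2u|^2+\sigma(\Delta u)^2\big]\,dx=\int_\Omega(\Delta u)^2\,dx-(1-\sigma)\int_{\partial\Omega}\kappa\,u_\nu^2\,,
\end{equation}
the last expression being valid when $\partial\Omega$ is smooth and $u$ vanishes on it, see \cite{book,ps}. We fix $0<\alpha<1<\beta$ and set
\[
P_{\alpha,\beta}(\Omega):=\Big\{p\in L^\infty(\Omega):\ \alpha\leq p\leq\beta,\ \int_\Omega p\,dx=|\Omega|\Big\}\,.
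\]
Writing $\lambda_1(\Omega,p)$ for the first eigenvalue of \eqref{weight}, we ask which plate of given area and mass has the lowest tone:
\begin{equation}\label{pbintro}
\inf_{|\Omega|=\pi R^2}\ \ \inf_{p\in P_{\alpha,\beta}(\Omega)}\lambda_1(\Omega,p)\,.
\end{equation}

The inner infimum is the \emph{composite plate} problem, the fourth order counterpart of the composite membrane problem \cite{chanillo}. Symmetry results for its solutions are known under Dirichlet conditions on balls and under Navier conditions $u=\Delta u=0$, see \cite{acp,CV,CV2}. In both cases the Poisson ratio drops out. For rectangles with two hinged and two free edges, where it does not, the problem was introduced in \cite{befafega}, and Berchio and Falocchi \cite{befa} obtained a partial symmetry result. Following \cite{begawe}, they polarize in a dual problem set in $L^2$, and they rely on an explicit expansion of the Green function. The difficulty stressed in \cite{befa} is our starting point: maximum principles are generally unavailable, and rearrangements do not preserve $H^2$. We look for a symmetrization which acts on the energy \eqref{energy} itself and needs no information on the Green function.

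The outer infimum in \eqref{pbintro} is, for $p\equiv1$, Rayleigh's question for the hinged plate. The other two classical boundary conditions are much better understood. The disk minimizes the first eigenvalue of the clamped plate, by Nadirashvili \cite{nad} and Ashbaugh--Benguria \cite{ab}; see \cite{abll} for the compliance and \cite{bl} for the quotients $\|\Delta u\|_s/\|u\|_q$. It maximizes the first nonzero eigenvalue of the free plate under tension with $\sigma=0$, by Chasman \cite{chasman}. For the hinged plate, Buoso and Lamberti \cite{bula} proved that the disk is a critical domain, see also \cite{buoso}. We know of no proof of its minimality for any $\sigma\in(-1,1)$.

In the limit case $\sigma=1$, minimality follows by rearranging $\Delta u$ and using Talenti's theorem \cite{talenti}. For $\sigma<1$ this goes in the wrong direction. If $u$ is superharmonic in a disk, the rearrangement preserves $\int(\Delta u)^2$ and replaces $u_\nu$ by its mean, so that it \emph{increases} \eqref{energy} unless $u_\nu$ is constant. Nor can one argue by approximation with polygons, because the boundary term in \eqref{energy} is absent on a polygon (the Sapond\v{z}yan--Babu\v{s}ka paradox, see \cite[Chapter 1]{book}).

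Our main result, Theorem \ref{principle}, is a P\'olya--Szeg\H{o} principle with constant one for every even, isotropic and convex function of the full Hessian. For the energy \eqref{energy} the method also identifies the equality cases. We thus solve \eqref{pbintro} and obtain the sharp isoperimetric inequalities for the first frequency, the compliance and the buckling load, for all $\sigma\in(-1,1)$. The closest earlier result known to us is due to Schumann \cite{schumann}, who found the sharp lower bound for the collapse load of a uniformly loaded, perfectly plastic, simply supported plate of arbitrary shape; this concerns one particular integrand of linear growth. Second derivatives of rearrangements were studied by Cianchi \cite{ci1,ci2}, whose second order P\'olya--Szeg\H{o} principle is aimed at optimal embeddings and holds up to multiplicative constants.

The proof averages the Hessian over the level lines of $u$ and keeps only two constraints on the averages. The first comes from the isoperimetric inequality, as in \cite{talenti}. The second comes from the total curvature of a closed curve, a tool used for the Monge--Amp\`ere equation in \cite{talenti2}. The new point is that these two constraints lose nothing. Their multipliers are expressed through the bending moments of a radial plate, and they solve a cooperative system of ODEs. Hence they have the right sign for every energy and every nonnegative load, see Lemma \ref{ode}.

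Section \ref{main} contains the functional setting and the statements, and Section \ref{explicit} gives the resulting constants. The proofs occupy Sections \ref{proof1}--\ref{proof3}, except for an estimate on Bessel functions which is left to the Appendix.

\section{Main results}\label{main}

Unless otherwise stated, $B$ is the disk centered at the origin with $|B|=|\Omega|$, and $R$ is its radius. Radial functions are identified with functions of $r=|x|$. The Schwarz rearrangement of a measurable function $f$ on $\Omega$ is the function on $B$ given by
\begin{equation}\label{schwarz}
f^*(r):=\big|\big\{t>0:\ |\{|f|>t\}|>\pi r^2\big\}\big|\,.
\end{equation}
For a bounded open set $\Omega\subset\R^2$ we put
\[
V(\Omega):=\big\{u\in W^{2,1}(\Omega)\cap C^0(\overline\Omega):\ u=0\text{ on }\partial\Omega\big\}\,,
\]
and we denote by $\Sym$ the space of real symmetric $2\times2$ matrices.

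\begin{definition}
The class $\WW$ consists of the convex functions $W:\Sym\to[0,+\infty)$ such that $W(0)=0$ and
\[
W(-A)=W(A)=W(Q^TAQ)\qquad\forall A\in\Sym,\quad\forall Q\in O(2)\,.
\]
\end{definition}

\begin{theorem}\label{principle}
Let $\Omega\subset\R^2$ be a bounded open set and let $u\in V(\Omega)$. Then there exists a radial, nonincreasing function $v\in V(B)$ such that $v\geq u^*$ in $B$ and
\begin{equation}\label{PS}
\int_B W(D^2v)\,dx\leq\int_\Omega W(D^2u)\,dx\qquad\forall\, W\in\WW\,.
\end{equation}
\end{theorem}

The function $v$ does not depend on $W$, and $u$ may change sign. In general one cannot take $v=u^*$. For instance, if $u$ consists of two paraboloids of different heights over two disjoint disks, then $u^*$ has a corner along a circle and $u^*\notin W^{2,1}(B)$. A first consequence is the following.

\begin{corollary}\label{norms}
Let $N\in\WW$ be a norm on $\Sym$ and let $1\leq s,q\leq\infty$. Among bounded open sets of given area, the disk minimizes
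\[
\inf_{u\in V(\Omega)\setminus\{0\}}\frac{\|N(D^2u)\|_{L^s(\Omega)}}{\|u\|_{L^q(\Omega)}}\,,
\]
and on the disk the infimum can be restricted to radial nonincreasing functions.
\end{corollary}

For $s=q=1$ the same proof applies with $|\int_\Omega u\,dx|$ in the denominator. The infimum is then the kinematic formula for the collapse pressure of a rigid-plastic plate with dissipation $N$. So the optimality of the disk found in \cite{schumann} holds for every even and isotropic yield criterion.

We now turn to elastic plates. In the rest of this section $\Omega$ is a bounded Lipschitz domain and $\sigma\in(-1,1)$. The energy space is
\[
\HH(\Omega):=H^2(\Omega)\cap H^1_0(\Omega)\subset V(\Omega)\,,
\]
on which the first expression in \eqref{energy} defines a Hilbert norm equivalent to the $H^2$ norm. All boundary value problems are understood in the corresponding weak sense. For $1\leq q<\infty$ and $p\in L^\infty(\Omega)$ with $p\geq0$, $p\not\equiv0$, we set
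\begin{equation}\label{lambdaq}
\lambda^{(q)}(\Omega,p):=\min_{u\in\HH(\Omega)\setminus\{0\}}\frac{\|u\|_\sigma^2}{\big(\int_\Omega p\,|u|^q\,dx\big)^{2/q}}\,,\qquad\text{so that}\qquad\lambda_1(\Omega,p)=\lambda^{(2)}(\Omega,p)\,.
\end{equation}
The minimum exists because $\HH(\Omega)$ embeds compactly into $C^0(\overline\Omega)$.

\begin{theorem}\label{FK}
For all $q$ and $p$ as above,
\[
\lambda^{(q)}(\Omega,p)\geq\lambda^{(q)}(B,p^*)\,.
\]
Equality holds if and only if, up to a translation, $\Omega=B$ and $p=p^*$ a.e. In that case every minimizer in \eqref{lambdaq} is, up to its sign, positive, radial and strictly decreasing.
\end{theorem}

The choice $q=2$, $p\equiv1$ gives the Faber--Krahn inequality for the hinged plate. For $\Omega=B$, $p\equiv1$ and $q\neq1,2$, it follows that the ground states of $\Delta^2u=|u|^{q-2}u$ under the boundary conditions in \eqref{weight} are radial. Their positivity was proved by Romani \cite{romani}, who left their symmetry open. Theorem \ref{FK} also leads to the solution of \eqref{pbintro}.

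\begin{corollary}\label{composite}
Let $r_0:=R\sqrt{(1-\alpha)/(\beta-\alpha)}$ and $\widehat p:=\beta\chi_{\{r<r_0\}}+\alpha\chi_{\{r_0\leq r<R\}}$. Then
\[
\lambda_1(\Omega,p)\geq\lambda_1(B,\widehat p\,)\qquad\forall\, p\in P_{\alpha,\beta}(\Omega)\,,
\]
with equality if and only if, up to a translation, $\Omega=B$ and $p=\widehat p$ a.e.
\end{corollary}

Next we consider a static load $f\in L^2(\Omega)$. The \emph{compliance} of the plate is
\begin{equation}\label{compl}
T(\Omega,f):=\max_{u\in\HH(\Omega)}\Big\{2\int_\Omega fu\,dx-\|u\|_\sigma^2\Big\}=\int_\Omega f\,u_f\,dx\,,
\end{equation}
where the maximizer $u_f$ solves $\Delta^2u_f=f$ under the boundary conditions in \eqref{weight}.

\begin{theorem}\label{SV}
For every $f\in L^2(\Omega)\setminus\{0\}$ we have $T(\Omega,f)\leq T(B,f^*)$. Equality holds if and only if, up to a translation, $\Omega=B$ and either $f=f^*$ a.e. or $f=-f^*$ a.e.
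\end{theorem}

The last statement concerns the \emph{buckling load}
\begin{equation}\label{buck}
\Lambda(\Omega):=\min_{u\in\HH(\Omega)\setminus\{0\}}\frac{\|u\|_\sigma^2}{\int_\Omega|\nabla u|^2\,dx}\,.
\end{equation}
It needs a further argument, since Theorem \ref{principle} does not compare the gradients of $u$ and $v$. We denote by $J_n$ and $I_n$ the Bessel and modified Bessel functions.

\begin{theorem}\label{buckling}
Let $k_\sigma$ be the first positive root of $kJ_2(k)=(1+\sigma)J_1(k)$. Then
\[
\Lambda(\Omega)\geq\Lambda(B)=\frac{\pi k_\sigma^2}{|\Omega|}\,,
\]
with equality if and only if $\Omega$ is a disk.
\end{theorem}

It is essential in all these results that the whole boundary is hinged. If the rectangle $(0,L)\times(0,1/L)$ is hinged only on the edges $x_1=0$ and $x_1=L$, the function $\sin(\pi x_1/L)$ shows that its first eigenvalue, for $p\equiv1$, is at most $(\pi/L)^4$. Thus the area gives no lower bound for partially hinged plates, and our results do not address the conjecture on such rectangles made in \cite[Section 3]{befa}. We also leave aside plates under tension and dimensions larger than two.

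\section{Explicit constants}\label{explicit}

Together with the classical formulas for circular plates \cite{tw}, the above theorems give sharp bounds which involve only $|\Omega|$ and $\sigma$.

\subsection{First frequency}
By Theorem \ref{FK} the first eigenfunction of the homogeneous unit disk is radial, hence a combination of $J_0(kr)$ and $I_0(kr)$. Imposing the boundary conditions, we obtain
\[
|\Omega|^2\,\lambda_1(\Omega,1)\geq\pi^2k^4\,,
\]
where $k$ is the first positive root of
\[
(1-\sigma)\big[J_1(k)I_0(k)+J_0(k)I_1(k)\big]=2kJ_0(k)I_0(k)\,.
\]
For $\sigma=0.3$ one has $k^4\approx24.4$, well below the value $33.4$ of the Navier problem.

\subsection{Uniform load}
On $B$ the deflection under the load $f\equiv1$ is $\frac1{64}(R^2-r^2)\big(\frac{5+\sigma}{1+\sigma}R^2-r^2\big)$. Theorem \ref{SV} then gives the Saint-Venant inequality
\[
T(\Omega,1)\leq\frac{7+\sigma}{1+\sigma}\,\frac{|\Omega|^3}{192\,\pi^2}\,.
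\]

\subsection{Concentrated load}
Let $G_\Omega$ be the Green function of the hinged plate, so that $G_\Omega(x,x)=\sup_u u(x)^2/\|u\|_\sigma^2$ and $G_\Omega(x,y)^2\leq G_\Omega(x,x)G_\Omega(y,y)$. If $u\in\HH(\Omega)$, the function $v$ of Theorem \ref{principle} belongs to $\HH(B)$ and satisfies $\max|u|\leq v(0)$ and $\|v\|_\sigma\leq\|u\|_\sigma$. Since $16\pi G_B(x,0)=\frac{3+\sigma}{1+\sigma}(R^2-r^2)+2r^2\log\frac rR$, we get
\[
|G_\Omega(x,y)|\leq G_B(0,0)=\frac{3+\sigma}{1+\sigma}\,\frac{|\Omega|}{16\,\pi^2}\qquad\forall x,y\in\Omega\,.
\]

\section{Proof of Theorem \ref{principle}}\label{proof1}

For $A\in\Sym$ with eigenvalues $\mu_1,\mu_2$ we define the seminorms
\[
\mm(A):=\tfrac12|\mu_1+\mu_2|\qquad\text{and}\qquad\dd(A):=\tfrac12|\mu_1-\mu_2|\,.
\]
The operator norm of $A$ is $\mm(A)+\dd(A)$, and $|A|^2=2\mm(A)^2+2\dd(A)^2$. The elements of $\WW$ are exactly the functions
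\begin{equation}\label{omega}
W(A)=\omega\big(\mm(A),\dd(A)\big)\,,
\end{equation}
where $\omega:\R^2\to[0,+\infty)$ is convex, even in each variable separately, and $\omega(0,0)=0$. Indeed, given $W$ one takes $\omega(m,d):=W({\rm diag}(m+d,m-d))$. Conversely, such an $\omega$ is nondecreasing in each variable on $[0,\infty)^2$, so \eqref{omega} is convex. From now on $W$ and $\omega$ are always related by \eqref{omega}. We call them \emph{regular} if $\omega$ is smooth and $c\,{\rm Id}\leq D^2\omega\leq C\,{\rm Id}$ on $\R^2$ for some $c,C>0$.

\subsection{Reduction to one variable}
We fix $R>0$, let $B$ be the centered disk of radius $R$, and write $L^2_r:=L^2((0,R);r\,dr)$.

\begin{definition}\label{triple}
A triple $(m,d,Y)$ of real functions on $(0,R)$ is {\em admissible} if $m$, $d$ and $Y/r$ belong to $L^2_r$ and, for a.e. $r$,
\begin{equation}\label{constraints}
Y(r)\leq X(r):=\frac2r\int_0^r m(s)\,s\,ds\qquad\text{and}\qquad Y(r)\leq r\big(m(r)+d(r)\big)\,.
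\end{equation}
Its {\em profile} is the continuous function $U(r):=\int_r^RY(s)\,ds$ on $[0,R]$.
\end{definition}

Let $\Hr$ be the space of radial functions in $\HH(B)$. For $h\in\Hr$ the eigenvalues of $D^2h$ are $h''$ and $h'/r$, and we set
\[
m_h:=-\frac12\Big(\frac{h'}r+h''\Big)\,,\qquad d_h:=-\frac12\Big(\frac{h'}r-h''\Big)\,,\qquad Y_h:=-h'\,.
\]
Then $(rY_h)'=2rm_h$, and the limit of $rY_h$ at $0$ vanishes because $Y_h/r\in L^2_r$. Hence $(m_h,d_h,Y_h)$ is admissible, both constraints in \eqref{constraints} are equalities, the profile is $h$, and
\begin{equation}\label{radialenergy}
\int_BW(D^2h)\,dx=2\pi\int_0^R\omega(m_h,d_h)\,r\,dr\,.
\end{equation}
Non-radial functions also produce admissible triples.

\begin{lemma}\label{reduction}
Let $\Omega\subset\R^2$ be a bounded open set with $|\Omega|\leq\pi R^2$. Let $u\in C^2(\Omega)\cap C^0(\overline\Omega)$ vanish on $\partial\Omega$, with $u\not\equiv0$ and $D^2u\in L^2(\Omega)$. Then there is an admissible triple $(m,d,Y)$ of nonnegative functions, with profile $u^*$, such that:
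\begin{itemize}
\item[$(i)$] $\displaystyle 2\pi\int_0^R\omega(m,d)\,r\,dr\leq\int_\Omega W(D^2u)\,dx$ for all $W\in\WW$;
\item[$(ii)$] $\displaystyle\int_\Omega|\nabla u|^2\,dx\leq2\pi\int_0^RXY\,r\,dr$;
\item[$(iii)$] if $Y=X>0$ a.e. in $(0,R)$ then, up to a translation, $\Omega=B$ and $u=u^*$ or $u=-u^*$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1: averages on level lines.}
Let $M:=\max|u|$. For $t\in[0,M)$ put
\[
\Omega_t:=\{|u|>t\}\,,\qquad\Gamma_t:=\{|u|=t\}\,,\qquad\rho(t):=\sqrt{|\Omega_t|/\pi}\,.
\]
The function $\rho$ is strictly decreasing. For $t>0$ the set $\{|u|\geq t\}$ is compact in $\Omega$, and $|u|$ is $C^2$ near it. So the set $\mathcal R\subset(0,M)$ of regular values of $|u|$ is open. It has full measure by Sard's theorem, which holds for $C^2$ functions of two variables. For $t\in\mathcal R$ the set $\Gamma_t=\partial\Omega_t$ is a nonempty finite union of disjoint closed $C^2$ curves. We set
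\[
L_+(t):=\int_{\Gamma_t}|\nabla u|\,,\qquad L_-(t):=\int_{\Gamma_t}\frac1{|\nabla u|}\,.
\]
By the coarea formula, $\rho\in C^1(\mathcal R)$ and $-2\pi\rho\rho'=L_->0$ there. Thus $\rho$ is a diffeomorphism of $\mathcal R$ onto an open set $E\subset(0,R)$. For $r=\rho(t)\in E$ and a continuous function $\varphi\geq0$ on $\Omega$ we define
\[
Y(r):=-\frac1{\rho'(t)}=\frac{2\pi r}{L_-(t)}\,,\qquad\langle\varphi\rangle(r):=\frac1{L_-(t)}\int_{\Gamma_t}\frac{\varphi}{|\nabla u|}\,.
\]
Outside $E$ we put $Y=\langle\varphi\rangle=0$. The change of variable $r=\rho(t)$ in \eqref{schwarz} gives
\[
u^*(r)=|\{t\in\mathcal R:\ \rho(t)>r\}|=\int_r^RY(s)\,ds\,.
\]
The same change of variable in the coarea formula gives
\begin{equation}\label{coarea}
\int_{\Omega_t\cap\{\nabla u\neq0\}}\varphi\,dx=2\pi\int_0^{\rho(t)}\langle\varphi\rangle(s)\,s\,ds\qquad\forall t\in[0,M)\,.
\end{equation}
We choose
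\[
m:=\langle\mm(D^2u)\rangle\,,\qquad d:=\langle\dd(D^2u)\rangle\,.
\]
Jensen's inequality yields $\omega(m,d)\leq\langle W(D^2u)\rangle$ on $E$, and both sides vanish outside $E$. So $(i)$ follows from \eqref{coarea} with $t=0$. Taking $W(A)=|A|^2$, we see that $m,d\in L^2_r$.

\smallskip
\textbf{Step 2: the two constraints.}
Outside $E$ the inequalities \eqref{constraints} are trivial, so let $r=\rho(t)\in E$. Since $D^2u=0$ a.e. on $\{\nabla u=0\}$, the divergence theorem and \eqref{coarea} give
\begin{equation}\label{flux}
L_+(t)=-\int_{\Omega_t}\Delta|u|\,dx\leq\int_{\Omega_t}2\,\mm(D^2u)\,dx=2\pi rX(r)\,.
\end{equation}
By the isoperimetric and Cauchy--Schwarz inequalities,
\begin{equation}\label{isop}
(2\pi r)^2\leq({\rm length}\,\Gamma_t)^2\leq L_+(t)L_-(t)\leq(2\pi r)^2\,\frac{X(r)}{Y(r)}\,,
\end{equation}
which is the first constraint.

If $\tau$ is the unit tangent and $\kappa$ the curvature of $\Gamma_t$, then
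\[
|\kappa|\,|\nabla u|=|D^2u\,\tau\cdot\tau|\leq\mm(D^2u)+\dd(D^2u)\,.
\]
A closed curve has total absolute curvature at least $2\pi$, and therefore
\[
2\pi\leq\int_{\Gamma_t}|\kappa|\leq\big(m(r)+d(r)\big)L_-(t)=2\pi\,\frac{r\big(m(r)+d(r)\big)}{Y(r)}\,.
\]
This is the second constraint. It implies $Y/r\in L^2_r$, so the triple is admissible. Moreover $\langle|\nabla u|^2\rangle=L_+/L_-\leq XY$ on $E$ by \eqref{flux}, and $(ii)$ follows from \eqref{coarea}.

\smallskip
\textbf{Step 3: proof of $(iii)$.}
The argument is of the kind used for the first order principle in \cite{bz}. Since $Y>0$ a.e., we have
\[
\int_{\mathcal R}|\rho'|\,dt=|E|=R\geq\rho(0)-\rho(M^-)\,.
\]
As $\rho$ is monotone, it follows that $\rho$ is absolutely continuous on $[0,M)$ and that $\rho(0)=R$.

Since $Y=X$ a.e., all the inequalities in \eqref{isop} are equalities for a.e. $t\in\mathcal R$. For these $t$, the set $\Omega_t$ is a disk and $|\nabla u|$ is constant on $\Gamma_t$. Every $\Omega_t$ with $t\in[0,M)$ is an increasing union of such disks, hence it is a disk, with some center $c(t)$. The disks are nested, so $|c(t)-c(t')|\leq|\rho(t)-\rho(t')|$ and $c$ is absolutely continuous.

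For every unit vector $e$ we have $|u|(c(t)+\rho(t)e)=t$. Differentiating, for a.e. $t$ we obtain
\[
-\big|\nabla u\big(c(t)+\rho(t)e\big)\big|\,\big(c'(t)\cdot e+\rho'(t)\big)=1\qquad\text{for all unit vectors }e\,.
\]
The first factor does not depend on $e$, so $c'(t)=0$. After a translation, $\Omega_0=B$ and $|u|=u^*$ in $B$. The open set $\Omega$ contains $B$ and $|\Omega|\leq|B|$, so $\Omega=B$. Finally, $u$ does not vanish in $B$, hence it has constant sign.
\end{proof}

\subsection{Radial plates and their bending moments}
Let $\omega$ be regular, with partial derivatives $\omega_m$ and $\omega_d$. Given a load $g\in L^2_r$ with $g\geq0$, we set
\[
F(r):=\int_0^rg(s)\,s\,ds\,.
\]
To each $v\in\Hr$ we associate the functions
\begin{equation}\label{moments}
a:=\tfrac12(\omega_m-\omega_d)(m_v,d_v)\,,\qquad b:=\omega_d(m_v,d_v)\,.
\end{equation}
In mechanical terms, $a$ and $a+b$ are the radial and the circumferential bending moments.

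\begin{definition}
A function $v\in\Hr$ is {\em calibrated} for $(\omega,g)$ if $D^2v$ is bounded, $a$ is Lipschitz continuous on $[0,R]$, and
\begin{equation}\label{equil}
ra'=b-F\quad\text{a.e. in }(0,R)\,,\qquad a(R)=0\,,
\end{equation}
\begin{equation}\label{signs}
0\leq b\leq F\quad\text{in }(0,R)\,.
\end{equation}
\end{definition}

Conditions \eqref{equil} are the equilibrium equation and the hinged boundary condition. The next lemma is a form of the complementary energy principle, in which $F-b$ and $b$ act as multipliers of the two constraints \eqref{constraints}.

\begin{lemma}\label{calibration}
Let $v$ be calibrated for $(\omega,g)$. Every admissible triple $(m,d,Y)$, with profile $U$, satisfies
\begin{equation}\label{calib}
\int_0^R\big[\omega(m,d)-gU\big]r\,dr\geq\int_0^R\big[\omega(m_v,d_v)-gv\big]r\,dr+\int_0^R(F-b)(X-Y)\,dr\,,
\end{equation}
and the last integrand is nonnegative. Equality in \eqref{calib} implies $m=m_v$ a.e.
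\end{lemma}

\begin{proof}
By \eqref{moments}, $\nabla\omega(m_v,d_v)=(2a+b,b)$. Convexity gives
\[
\omega(m,d)-\omega(m_v,d_v)\geq2a\,(m-m_v)+b\,(m+d-m_v-d_v)\,,
\]
and the inequality is strict wherever $m\neq m_v$. We multiply by $r$ and integrate. Since $2r(m-m_v)=\big(r(X-Y_v)\big)'$ and $r(X-Y_v)$ vanishes at $0$, an integration by parts and \eqref{equil} give
\[
\int_0^R2a\,(m-m_v)\,r\,dr=\int_0^R(F-b)(X-Y_v)\,dr\,.
\]
Since $b\geq0$, $r(m+d)\geq Y$ and $r(m_v+d_v)=Y_v$, we also have
\[
\int_0^Rb\,(m+d-m_v-d_v)\,r\,dr\geq\int_0^Rb\,(Y-Y_v)\,dr\,.
\]
The two right hand sides add up to
\[
\int_0^RF\,(Y-Y_v)\,dr+\int_0^R(F-b)(X-Y)\,dr\,.
\]
By Fubini's theorem the first of these integrals equals $\int_0^Rg\,(U-v)\,r\,dr$. The second has a nonnegative integrand by \eqref{constraints} and \eqref{signs}.
\end{proof}

The crucial fact is that \eqref{signs} follows from equilibrium, whatever the energy is.

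\begin{lemma}\label{ode}
Let $\omega$ be regular, and let $g\geq0$ be bounded and vanish on $(0,\delta)$ for some $\delta\in(0,R)$. Then there exists a nonincreasing $v\in\Hr$ which is calibrated for $(\omega,g)$.
\end{lemma}

\begin{proof}
We use the principal curvatures $\zeta=-v''$ and $\psi=-v'/r$ as variables and put
\[
w(\zeta,\psi):=\omega\Big(\frac{\psi+\zeta}2,\frac{\psi-\zeta}2\Big)\,.
\]
Subscripts on $w$ denote partial derivatives. Formulas \eqref{moments} become $a=w_1$ and $b=w_2-w_1$. The function $w$ is symmetric in its two variables, and its Hessian is bounded and uniformly positive definite. In particular, the equation $w_1(\zeta,\psi)=a$ has a unique solution $\zeta=Z(a,\psi)$, and $Z$ is smooth and globally Lipschitz.

\smallskip
\textbf{Step 1: equilibrium.}
We consider the system
\begin{equation}\label{system}
r\psi'=Z(a,\psi)-\psi\,,\qquad ra'=w_2\big(Z(a,\psi),\psi\big)-a-F(r)\,.
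\end{equation}
For each $c\in\R$, the constants $\psi=c$, $a=w_1(c,c)$ solve \eqref{system} with $F$ replaced by $0$, because $w_1(c,c)=w_2(c,c)$. We take this solution on $[0,\delta]$, where $F=0$, and continue it as a solution of \eqref{system}. On $[\delta,R]$ the system is globally Lipschitz in $(\psi,a)$. So the solution exists up to $R$, is of class $C^1$ on $[0,R]$, and depends continuously on $c$.

Comparing it with the constant solution by Gronwall's lemma, we see that $|a(R)-w_1(c,c)|$ is bounded independently of $c$. Since $w_1(c,c)=\frac12\omega_m(c,0)\to\pm\infty$ as $c\to\pm\infty$, we can choose $c$ so that $a(R)=0$.

We now set $\zeta:=Z(a,\psi)$ and $v(r):=\int_r^R\psi(s)\,s\,ds$. Then $v$ is a quadratic polynomial near the origin and $v\in C^2(\overline B)$. Moreover $-v'/r=\psi$ and $-v''=\psi+r\psi'=\zeta$. Hence $a$ is the function in \eqref{moments}, and \eqref{equil} holds.

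\smallskip
\textbf{Step 2: the signs.}
Let $y:=\psi-\zeta=2d_v$ and $z:=F-b$. Both functions are Lipschitz and vanish on $[0,\delta]$, and \eqref{system} reads $r\psi'=-y$, $ra'=-z$. Differentiating $a=w_1(\zeta,\psi)$ we get
\[
r\zeta'=\frac{w_{12}\,y-z}{w_{11}}\,.
\]
We insert this in the derivatives of $y=\psi-\zeta$ and of $z=F+a-w_2(\zeta,\psi)$, and find a.e. in $(\delta,R)$
\begin{equation}\label{coop}
\begin{cases}
\ ry'=-\Big(1+\dfrac{w_{12}}{w_{11}}\Big)\,y+\dfrac1{w_{11}}\,z\\[3mm]
\ rz'=\dfrac{w_{11}w_{22}-w_{12}^2}{w_{11}}\,y-\Big(1-\dfrac{w_{12}}{w_{11}}\Big)\,z+r^2g\,.
\end{cases}
\end{equation}
We view \eqref{coop} as a linear system for $(y,z)$ with continuous coefficients. Its off-diagonal coefficients are positive, by the convexity of $w$. For $C$ large, $e^{Cr}(y,z)$ therefore solves a linear system with nonnegative coefficients, nonnegative source and zero data at $r=\delta$. All its Picard iterates are nonnegative, so $y\geq0$ and $z\geq0$.

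The inequality $z\geq0$ means $b\leq F$. From $d_v\geq0$ we get $b\geq0$, since $\omega$ is convex and even in $d$. This proves \eqref{signs}.

Finally, $a'\leq0$ and $a(R)=0$ give $a\geq0$, so $\omega_m(m_v,d_v)=2a+b\geq0$. As $\omega$ is strictly convex and even in $m$, we deduce $m_v\geq0$. Hence $-rv'=2\int_0^rm_v\,s\,ds\geq0$.
\end{proof}

\medskip
\textbf{Proof of Theorem \ref{principle} completed.}
We may assume $u\not\equiv0$. In Steps 1 and 2, $\Omega$ and $u$ are as in Lemma \ref{reduction}; in particular we only require $|\Omega|\leq|B|$. We set
\[
K:=\{h\in\Hr:\ h\text{ is nonincreasing and }h\geq u^*\}\,,
\]
which is closed and convex. For $W$ regular we define
\[
\Phi_W(h):=\int_BW(D^2h)\,dx-\int_\Omega W(D^2u)\,dx\,,\qquad K_W:=\{h\in K:\ \Phi_W(h)\leq0\}\,.
\]
The functional $\Phi_W$ is of class $C^1$, strictly convex and coercive on $\Hr$. Hence $K_W$ is weakly compact.

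\smallskip
\textbf{Step 1: $K_W\neq\emptyset$ for every regular $W$.}
For $n\geq2$ let $A_n:=\{R/n<|x|<R\}$, and let $v_n$ be the minimizer over $\Hr$ of
\[
\Phi_W(h)+n\int_{A_n}\big[(u^*-h)^+\big]^2dx\,.
\]
The load $g_n:=2n\,(u^*-v_n)^+\chi_{A_n}$ is radial, bounded, nonnegative and zero near the origin. The Euler--Lagrange equation says that $v_n$ is a critical point of the strictly convex functional $h\mapsto\Phi_W(h)-\int_Bg_nh\,dx$ on $\Hr$, hence its unique minimizer.

The function given by Lemma \ref{ode} for $g=g_n$ minimizes the same functional, by Lemma \ref{calibration} applied to the triples $(m_h,d_h,Y_h)$. So it coincides with $v_n$, which is therefore nonincreasing and calibrated for $(\omega,g_n)$.

We now apply Lemma \ref{calibration} to the triple associated with $u$. By Lemma \ref{reduction}-$(i)$ and \eqref{radialenergy},
\[
0\geq\Phi_W(v_n)+\int_Bg_n(u^*-v_n)\,dx=\Phi_W(v_n)+2n\int_{A_n}\big[(u^*-v_n)^+\big]^2dx\,.
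\]
Thus $(v_n)$ is bounded in $\Hr$ and $\int_{A_n}[(u^*-v_n)^+]^2dx\to0$. A subsequence converges weakly in $\Hr$ and uniformly, and its limit belongs to $K_W$.

\smallskip
\textbf{Step 2: one function for all $W$.}
We use the separation argument of \cite{fgh}. Let $W_1,\dots,W_n$ be regular and let
\[
\mathcal C:=\{\xi\in\R^n:\ \text{there is }h\in K\text{ with }\Phi_{W_i}(h)\leq\xi_i\text{ for all }i\}\,.
\]
This set is nonempty and convex. It is closed by coercivity and weak lower semicontinuity. Suppose that $0\notin\mathcal C$. Then there is $\theta\in\R^n\setminus\{0\}$ with $\theta\cdot\xi>0$ for all $\xi\in\mathcal C$. Since $\mathcal C+[0,\infty)^n=\mathcal C$, all the $\theta_i$ are nonnegative. So $W:=\sum\theta_iW_i$ is regular and $\Phi_W>0$ on $K$, contradicting Step 1.

Hence $0\in\mathcal C$, and the weakly compact sets $K_W$ have the finite intersection property. It follows that some $v\in K$ satisfies \eqref{PS} for all regular $W$.

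If $\omega$ is globally Lipschitz and $\eta_\varepsilon$ is a standard radial mollifier on $\R^2$, then
\[
\omega_\varepsilon(m,d):=(\omega*\eta_\varepsilon)(m,d)-(\omega*\eta_\varepsilon)(0,0)+\varepsilon(m^2+d^2)
\]
is regular and $|\omega_\varepsilon-\omega|\leq C\varepsilon(1+m^2+d^2)$. Letting $\varepsilon\to0$, we get \eqref{PS} for all Lipschitz $W\in\WW$. An arbitrary $W\in\WW$ is the increasing limit of the Lipschitz elements of $\WW$ given by
\begin{equation}\label{infconv}
W^{(n)}(A):=\inf_{A'\in\Sym}\big\{W(A')+n|A-A'|\big\}\,.
\end{equation}
By monotone convergence, \eqref{PS} holds for all $W\in\WW$.

\smallskip
\textbf{Step 3: general $u\in V(\Omega)$.}
Let $(\varphi_i)_{i\geq1}\subset C_c^\infty(\Omega)$ be a locally finite partition of unity. As in the Meyers--Serrin theorem, we mollify each $\varphi_iu$ with an error at most $2^{-i}/n$, both in $W^{2,1}$ and uniformly, keeping the supports compact and locally finite in $\Omega$. The sum $u_n$ of these mollifications is smooth in $\Omega$, and its distance from $u$ is at most $1/n$ in both norms. Moreover $u_n-u$ is a uniform limit of compactly supported continuous functions, so $u_n\in V(\Omega)$.

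For $n$ large, the open set $\{|u_n|>1/n\}$ is nonempty and relatively compact in $\Omega$. On this set the function $|u_n|-1/n$ satisfies the assumptions of Lemma \ref{reduction}. Step 2 provides a nonincreasing $v_n\in\Hr$ such that
\begin{equation}\label{approx}
v_n\geq u^*-\frac2n\,,\qquad\int_BW(D^2v_n)\,dx\leq\int_\Omega W(D^2u_n)\,dx\quad\forall\, W\in\WW\,.
\end{equation}
We take $W(A)=(|A|-L)^+$ with $L\geq0$. Since $D^2u_n$ converges in $L^1(\Omega)$, the sequence $(D^2v_n)$ is bounded and equi-integrable in $L^1(B)$. From $|v_n'|\leq r|D^2v_n|$ and $v_n(R)=0$ it follows that $(\nabla v_n)$ is equi-integrable too, and that $(v_n)$ is bounded and equicontinuous on $[0,R]$.

By the Dunford--Pettis and Arzel\`a--Ascoli theorems, a subsequence converges weakly in $W^{2,1}(B)$ and uniformly to some $v\in V(B)$. This function is radial and nonincreasing, and $v\geq u^*$. For Lipschitz $W\in\WW$ we pass to the limit in \eqref{approx}, by weak lower semicontinuity on the left and strong convergence on the right. The general case follows again from \eqref{infconv}.\qed

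\section{Proof of Theorems \ref{FK} and \ref{SV} and of the corollaries}\label{proof2}

\subsection{Proof of Corollary \ref{norms}}
Given $u\in V(\Omega)\setminus\{0\}$ with finite quotient, let $v$ be as in Theorem \ref{principle}. Then $\|v\|_{L^q(B)}\geq\|u\|_{L^q(\Omega)}$. Moreover $\|N(D^2v)\|_{L^s(B)}\leq\|N(D^2u)\|_{L^s(\Omega)}$. To see this, use \eqref{PS} with $W=N^s$ if $s<\infty$, and with $W=(N-\|N(D^2u)\|_\infty)^+$ if $s=\infty$.\qed

\subsection{The Kirchhoff--Love energy}
The energy $\frac12\|u\|_\sigma^2$ corresponds to the regular function
\begin{equation}\label{omegasigma}
\omega(m,d)=(1+\sigma)m^2+(1-\sigma)d^2\,.
\end{equation}
In this case the bending moments are explicit, and we can treat the equality cases.

\begin{lemma}\label{quadratic}
Let $u\in\HH(\Omega)\cap C^2(\Omega)$, $u\not\equiv0$. Let $g\in L^2(B)\setminus\{0\}$ be radial, nonnegative and nonincreasing. Then
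\begin{equation}\label{load}
2\int_Bg\,u^*\,dx-\|u\|_\sigma^2\leq T(B,g)\,.
\end{equation}
If equality holds, then $u^*$ is strictly decreasing and, up to a translation, $\Omega=B$ and $u=\pm u^*$.
\end{lemma}

\begin{proof}
The function $F$ is nondecreasing, and $0<F(r)\leq Cr$ on $(0,R]$ by the Cauchy--Schwarz inequality. We define
\[
b(r):=\frac{1-\sigma}{r^2}\int_0^rF(s)\,s\,ds\,,\qquad a(r):=\int_r^R\frac{F(s)-b(s)}s\,ds\,.
\]
Since $F$ is nondecreasing and $|\sigma|<1$,
\begin{equation}\label{strict}
0<b\leq\frac{1-\sigma}2\,F<F\qquad\text{in }(0,R]\,.
\end{equation}
We have $ra'=b-F$ and $rb'=(1-\sigma)F-2b$, so $a$ and $b$ are Lipschitz. The functions
\[
\widetilde m:=\frac{2a+b}{2(1+\sigma)}>0\,,\qquad\widetilde d:=\frac b{2(1-\sigma)}
\]
satisfy $r\widetilde m'=-F/2$ and $r\widetilde d\,'=F/2-2\widetilde d$. Therefore $\big(r(\widetilde m+\widetilde d)\big)'=\widetilde m-\widetilde d$. It follows that $v(r):=\int_r^R(\widetilde m+\widetilde d)\,s\,ds$ has a Lipschitz gradient, with $m_v=\widetilde m$ and $d_v=\widetilde d$. Its moments \eqref{moments}, for $\omega$ as in \eqref{omegasigma}, are exactly $a$ and $b$. So $v$ is calibrated for $(\omega,g)$.

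Let $(m,d,Y)$ be the triple associated with $u$. Lemmas \ref{reduction} and \ref{calibration} give
\[
2\int_Bg\,u^*\,dx-\|u\|_\sigma^2\leq2\int_Bg\,v\,dx-\|v\|_\sigma^2-4\pi\int_0^R(F-b)(X-Y)\,dr\leq T(B,g)\,.
\]
Assume that equality holds in \eqref{load}. Then $Y=X$ a.e., by \eqref{strict}. Equality also holds in \eqref{calib}, so $m=\widetilde m>0$ a.e. and $X>0$. Hence $u^*$ is strictly decreasing, and Lemma \ref{reduction}-$(iii)$ applies.
\end{proof}

We shall use two standard facts. First, if $u\in H^2(\Omega)$ and $\Delta^2u\in L^2(\Omega)$, then $u\in H^4_{\rm loc}(\Omega)\subset C^2(\Omega)$. Second, the Hardy--Littlewood inequality $\int_\Omega|f\varphi|\,dx\leq\int_Bf^*\varphi^*dx$ holds. When $\Omega=B$ and $\varphi=\varphi^*$ is strictly decreasing, equality in it forces $|f|=f^*$ a.e. Indeed, among the subsets of $B$ with a given measure, only the centered disk maximizes the integral of $\varphi$, up to null sets, and this applies to each set $\{|f|>t\}$.

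\subsection{Proof of Theorem \ref{FK}}
We write $\lambda:=\lambda^{(q)}(\Omega,p)$ and $\lambda_*:=\lambda^{(q)}(B,p^*)$. Let $u$ be a minimizer in \eqref{lambdaq} with $\int_\Omega p|u|^qdx=1$, so that $\|u\|_\sigma^2=\lambda$. Put $f:=p\,|u|^{q-1}{\rm sign}\,u\in L^\infty(\Omega)$. By H\"older's inequality, $\int_\Omega fh\,dx\leq\lambda^{-1/2}\|h\|_\sigma$ for all $h\in\HH(\Omega)$, with equality for $h=u$. Hence $u=\lambda u_f$, and so $u\in C^2(\Omega)$.

By the Hardy--Littlewood inequality, $\theta:=\big(\int_Bp^*(u^*)^qdx\big)^{1/q}\geq1$. We choose
\[
g:=\lambda\,p^*\,(u^*/\theta)^{q-1}\,,
\]
meaning $g=\lambda p^*$ if $q=1$. This load satisfies the assumptions of Lemma \ref{quadratic}, and $\int_Bg\,u^*dx=\lambda\theta$. For $h\in\HH(B)$, H\"older's inequality gives
\[
\int_Bg\,h\,dx\leq\lambda\Big(\int_Bp^*|h|^q\,dx\Big)^{1/q}\leq\frac{\lambda}{\sqrt{\lambda_*}}\,\|h\|_\sigma\,,
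\]
so that $T(B,g)\leq\lambda^2/\lambda_*$. By Lemma \ref{quadratic},
\begin{equation}\label{chain}
\lambda\leq2\lambda\theta-\lambda=2\int_Bg\,u^*\,dx-\|u\|_\sigma^2\leq T(B,g)\leq\frac{\lambda^2}{\lambda_*}\,.
\end{equation}
This proves $\lambda\geq\lambda_*$.

If $\lambda=\lambda_*$, all the inequalities in \eqref{chain} are equalities. By Lemma \ref{quadratic}, up to a translation $\Omega=B$ and $u=\pm u^*$, with $u^*$ strictly decreasing. This holds for every minimizer $u$. Moreover $\theta=1$, that is, $\int_Bp\,(u^*)^qdx=\int_Bp^*(u^*)^qdx$. Hence $p=p^*$ a.e. The converse implication is obvious.\qed

\subsection{Proof of Corollary \ref{composite}}
If $p\in P_{\alpha,\beta}(\Omega)$, then $p^*$ and $\widehat p$ belong to $P_{\alpha,\beta}(B)$. Let $u$ be a positive minimizer for $\lambda_1(B,p^*)$. It is radial and strictly decreasing by Theorem \ref{FK}. We have
\[
\int_B(\widehat p-p^*)\,u^2\,dx=\int_B(\widehat p-p^*)\big(u^2-u(r_0)^2\big)\,dx\geq0\,,
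\]
because the last integrand is nonnegative, and equality holds only if $p^*=\widehat p$ a.e. Using $u$ as a test function, we get $\lambda_1(B,p^*)\geq\lambda_1(B,\widehat p\,)$, with strict inequality unless $p^*=\widehat p$ a.e. Theorem \ref{FK} now gives the statement.\qed

\subsection{Proof of Theorem \ref{SV}}
Let $u:=u_f$. Then $u\not\equiv0$ and $u\in C^2(\Omega)$. The Hardy--Littlewood inequality and Lemma \ref{quadratic} give
\[
T(\Omega,f)=2\int_\Omega fu\,dx-\|u\|_\sigma^2\leq2\int_Bf^*u^*\,dx-\|u\|_\sigma^2\leq T(B,f^*)\,.
\]
Suppose that equality holds. After a translation, and possibly a change of sign of $f$, we have $\Omega=B$, and $u=u^*$ is positive and strictly decreasing. Moreover $\int_Bfu^*dx=\int_B|f|u^*dx=\int_Bf^*u^*dx$. The first equality gives $f\geq0$ and the second gives $f=f^*$ a.e. The converse is obvious.\qed

\section{Proof of Theorem \ref{buckling}}\label{proof3}

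By scaling we may take $R=1$. We write $k:=k_\sigma$ and define
\[
\gamma(r):=\frac{kr\,J_2(kr)}{J_1(kr)}=1-\frac{kr\,J_1'(kr)}{J_1(kr)}\qquad\forall r\in(0,1]\,.
\]
By Lemma \ref{bessel} in the Appendix, $J_1(kr)>0$ on $(0,1]$ and
\begin{equation}\label{gammabound}
0<2(1-\sigma)\gamma(r)<k^2r^2\qquad\forall r\in(0,1]\,.
\end{equation}
Bessel's equation and the definition of $k$ give
\begin{equation}\label{riccati}
r\gamma'=\gamma^2-2\gamma+k^2r^2\,,\qquad\gamma(1)=1+\sigma\,.
\end{equation}
The proof rests on an identity of Picone type in which both constraints \eqref{constraints} appear.

\begin{lemma}\label{picone}
Let $(m,d,Y)$ be an admissible triple, and put $\xi:=X/r$ and $\eta:=Y/r$. Then
\begin{equation}\label{piconeid}
\int_0^1\big[2(1+\sigma)m^2+2(1-\sigma)d^2-k^2XY\big]\,r\,dr=\int_0^1\mathcal Q\,r\,dr\,,
\end{equation}
where
\begin{equation}\label{Q}
\begin{split}
\mathcal Q:={}&2(1+\sigma)\Big(m-\xi+\frac{\gamma\xi}2\Big)^2+2(1-\sigma)\Big(d-\frac{\gamma\xi}2\Big)^2\\
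&+2(1-\sigma)\gamma\,\xi\,(m+d-\eta)+\big[k^2r^2-2(1-\sigma)\gamma\big]\,\xi\,(\xi-\eta)\,.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
In the variable $r^2$, the function $\xi$ is the running mean of $m$. So $\xi\in L^2_r$ by Hardy's inequality, and all the terms are integrable. Expanding \eqref{Q} we find
\[
\begin{split}
\mathcal Q={}&2(1+\sigma)m^2+2(1-\sigma)d^2-k^2r^2\xi\eta\\
&+(\gamma^2-2\gamma+k^2r^2)\,\xi^2-2(1+\sigma-\gamma)\,\xi\,(2m-\xi)\,.
\end{split}
\]
By \eqref{riccati} and $X'=2m-\xi$, the second line equals $-\frac1r\big[(1+\sigma-\gamma)X^2\big]'$. The function $(1+\sigma-\gamma)X^2$ vanishes at $r=1$. It also tends to $0$ as $r\to0$, since $X(r)^2\leq2\int_0^rm^2s\,ds$. Integrating against $r\,dr$ we obtain \eqref{piconeid}.
\end{proof}

\textbf{Proof of Theorem \ref{buckling} completed.}
Let $u$ be a minimizer in \eqref{buck}. It solves $\Delta^2u+\Lambda(\Omega)\Delta u=0$, so it is smooth in $\Omega$. Let $(m,d,Y)$ be the triple given by Lemma \ref{reduction}. Then $\xi\geq0$, $\eta\leq\xi$ and $\eta\leq m+d$. By \eqref{gammabound}, each of the four terms in \eqref{Q} is nonnegative. Parts $(i)$ and $(ii)$ of Lemma \ref{reduction}, together with \eqref{omegasigma} and \eqref{piconeid}, give
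\[
\|u\|_\sigma^2-k^2\int_\Omega|\nabla u|^2\,dx\geq2\pi\int_0^1\mathcal Q\,r\,dr\geq0\,.
\]
Hence $\Lambda(\Omega)\geq k^2$, and in particular $\Lambda(B)\geq k^2$.

The triple of $h(r):=J_0(kr)-J_0(k)$ has $X=Y=kJ_1(kr)$, $m=(1-\gamma/2)\xi$ and $d=\gamma\xi/2$. So $\mathcal Q\equiv0$ for this triple. By \eqref{radialenergy} and \eqref{piconeid}, $\|h\|_\sigma^2=k^2\int_B|\nabla h|^2dx$. Thus $\Lambda(B)=k^2$.

Finally, suppose that $\Lambda(\Omega)=k^2$. Then all four terms in \eqref{Q} vanish a.e. for the triple of $u$. The first one gives $X'=2m-\xi=(1-\gamma)X/r$, so $X=c\,J_1(kr)$ for some constant $c$. Since $X\geq Y\geq0$ and $Y\not\equiv0$, we have $c>0$. The last term and \eqref{gammabound} then give $Y=X>0$ a.e. By Lemma \ref{reduction}-$(iii)$, $\Omega$ is a disk.\qed

\section*{Appendix}

\begin{lemma}\label{bessel}
Let $\sigma\in(-1,1)$ and let $j_1<j_2<\dots$ be the positive zeros of $J_1$. The equation $kJ_2(k)=(1+\sigma)J_1(k)$ has exactly one root $k$ in $(0,j_1)$, and
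\[
0<2(1-\sigma)\,\frac{J_2(z)}{z\,J_1(z)}<1\qquad\forall z\in(0,k]\,.
\]
\end{lemma}

\begin{proof}
We take the logarithmic derivative of the product $J_1(z)=\frac z2\prod_n(1-z^2/j_n^2)$ and use $J_2=J_1/z-J_1'$. This gives
\[
S(z):=\frac{J_2(z)}{z\,J_1(z)}=\sum_{n=1}^\infty\frac2{j_n^2-z^2}\,.
\]
Hence $S$ is positive and increasing on $[0,j_1)$, and $z^2S(z)$ increases there from $0$ to $+\infty$. So $k^2S(k)=1+\sigma$ for exactly one $k\in(0,j_1)$.

The power series of $J_1$ and $J_2$ give $S(0)=\frac14$. In particular $2/j_1^2<\frac14$, that is, $j_1^2>8$. It follows that
\[
S(k)-\frac14=\sum_{n=1}^\infty\frac{2k^2}{j_n^2\,(j_n^2-k^2)}\leq\frac{k^2S(k)}{j_1^2}<\frac{1+\sigma}8\,.
\]
Therefore, for $z\in(0,k]$,
\[
2(1-\sigma)S(z)\leq2(1-\sigma)S(k)<\frac{(1-\sigma)(3+\sigma)}4=1-\frac{(1+\sigma)^2}4<1\,.\qedhere
\]
\end{proof}

\end{document}
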